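\documentclass[letterpaper, 11pt, reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\P}{\mathbf{P}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\dl}{\delta}
\newcommand{\ld}{\lambda}
\newcommand{\s}{\sigma}
\newcommand{\dt}{\partial_t}
\newcommand{\nb}{\nabla}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
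\newcommand{\wt}{\widetilde}
\newcommand{\ft}{\widehat}
\newcommand{\ind}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1 \rangle}
\newcommand{\wick}[1]{{:}\,#1\,{:}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Sharp growth of Sobolev norms for 2-$d$ stochastic NLW]
{Sharp growth of Sobolev norms for the two-dimensional stochastic cubic nonlinear wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the long-time behavior of the renormalized defocusing cubic wave equation on the two-dimensional torus, forced by space-time white noise and without damping. For finite energy data and $\frac14\le s<1$, we prove that the running maximum of the $\H^s$-norm of the nonlinear part of the solution is almost surely $t^{\frac12+2s+o(1)}$. The previously known bound was double exponential. We also show that, at most times, the solution concentrates on the two values $\pm(\frac{3\pi}{2}t\log t)^{1/2}$. The proof rests on a monotonicity formula, obtained by renormalizing a time-dependent energy and its time derivative together.
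\end{abstract}

\maketitle

\section{Introduction}

\subsection{General context}

How fast can the Sobolev norms of a nonlinear wave grow on a compact domain? Iterating a local theory typically gives an exponential bound. For many deterministic equations, this has been improved to a polynomial bound, starting with Bourgain \cite{BO96}; see \cite{PTV} for an approach by modified energies. These bounds rely on a conserved energy, and matching lower bounds are rarely available.

For a two-dimensional wave equation driven by space-time white noise, the energy is infinite and the nonlinearity has to be renormalized. The local theory is due to Gubinelli, Koch, and Oh \cite{GKO}. In the presence of damping, the Gibbs measure is invariant, and Bourgain's argument \cite{BO94} gives logarithmic bounds for Gibbsian data \cite{GKOT}. Without damping, the noise heats the system indefinitely and this argument does not apply. Gubinelli, Koch, Oh, and Tolomeo \cite{GKOT} nevertheless proved global well-posedness in the cubic case by a variant of the $I$-method, and Tolomeo \cite{Tol} extended this to the plane. The argument of \cite{GKOT} gives a {\it double exponential} bound on the Sobolev norms. In \cite[Remark 1.3\,(ii)]{GKOT}, the authors raise the problem of improving this bound, note that a new approach would be needed, and point out that at best a polynomial bound can be expected. To our knowledge, no better bound has appeared since.

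In this paper, we prove that the growth is polynomial and we determine the exponent. Our main tool comes from a different subject. In order to prove quasi-invariance of Gaussian measures for the deterministic cubic wave equation, Oh and Tzvetkov \cite{OTz} weighted a Gaussian measure by a quartic correction to its energy, and renormalized this correction so that a single counterterm removes the divergences of both the energy and its time derivative. We carry out such a {\it simultaneous renormalization} for a Gaussian measure whose temperature increases with time.

\subsection{Main results}

Let $\T^2=(\R/2\pi\Z)^2$, with the normalized Lebesgue measure. Set $J=\sqrt{1-\Delta}$ and $\H^s=H^s(\T^2)\times H^{s-1}(\T^2)$, and write $\vec u=(u,\dt u)$. We consider
\begin{equation}\label{SNLW}
\dt^2u+(1-\Delta)u+\wick{u^3}=\xi,\qquad \vec u(0)=(u_0,u_1)\in\H^1,
\end{equation}
where $\xi=\dt W$ and $W$ is a cylindrical Wiener process on $L^2(\T^2;\R)$. Let $\Psi$ solve $\dt^2\Psi+J^2\Psi=\xi$ with zero data, and let $\pi_N$ be the projector onto the frequencies $\{|n|_\infty<N\}$. With $\jb n=(1+|n|^2)^{1/2}$, we have
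\[
\s_N(t):=\E\big[\pi_N\Psi(t,x)^2\big]=\sum_{|n|_\infty<N}\bigg(\frac{t}{2\jb n^2}-\frac{\sin(2t\jb n)}{4\jb n^3}\bigg).
\]
The Wick powers are $\wick{\Psi^j}=\lim_{N\to\infty}H_j(\pi_N\Psi;\s_N)$, where $H_j(x;\s)=e^{-\frac\s2\partial_x^2}x^j$ is the Hermite polynomial. As in \cite{GKO,GKOT}, a solution to \eqref{SNLW} is $u=\Psi+w$, where
\begin{equation}\label{eqw}
\dt^2w+J^2w+w^3+3w^2\Psi+3w\,\wick{\Psi^2}+\wick{\Psi^3}=0,\qquad \vec w(0)=(u_0,u_1).
\end{equation}
By \cite[Theorem 1.2]{GKOT}, the solution to \eqref{eqw} is almost surely global, with $\vec w\in C(\R_+;\H^s)$ for every $s<1$. Our first result gives its rate of growth.

\begin{theorem}\label{THM:1}
Let $(u_0,u_1)\in\H^1$. Then, almost surely, for every $\frac14\le s<1$,
\[
\lim_{t\to\infty}\frac{1}{\log t}\,\log\Big(\sup_{0\le t'\le t}\|\vec w(t')\|_{\H^s}\Big)=\frac12+2s .
\]
\end{theorem}

The lower bound is a consequence of the following description of the solution. A set $\mathcal T\subset[2,\infty)$ has logarithmic density one if $(\log t)^{-1}\int_2^t\ind_{\mathcal T}(t')\frac{dt'}{t'}\to1$.

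\begin{theorem}\label{THM:2}
Let $(u_0,u_1)\in\H^1$. Then, almost surely, $\sup_{t\ge2}(t\log t)^{-\frac12}\|w(t)\|_{L^2}<\infty$, and there is a random set $\mathcal T$ of logarithmic density one such that
\begin{equation}\label{cond}
\mathcal D(t):=\bigg\|\frac{|\pi_{\sqrt{t\log t}}\,u(t)|}{\sqrt{t\log t}}-\sqrt{\frac{3\pi}{2}}\,\bigg\|_{L^2}\longrightarrow0
\qquad\text{as } t\to\infty,\ t\in\mathcal T.
\end{equation}
\end{theorem}

\subsection{Remarks \& comments}

The linear solution behaves quite differently: $\pi_{\sqrt{t\log t}}\Psi(t,x)$ is a centered Gaussian variable with variance close to $\frac\pi2t\log t$. The nonlinear solution has three times this mean square and, asymptotically, constant modulus. We refer to \eqref{cond} as {\it condensation}.

The exponent in Theorem \ref{THM:1} can be understood as follows. At frequencies around $\sqrt t$, the Wick ordered potential looks like the double well $\frac14(u^2-3\s)^2$ with $\s\approx\frac\pi2t\log t$. The same reordering of Wick powers underlies the phase transition in the $\Phi^4_2$-model \cite{GJS}. In either well, the curvature is of order $t\log t$. Hence, by time $t$, a wave of frequency $n$ has acquired a phase of order $t^2\log t/|n|$, and $u$ differs from $\Psi$ up to frequencies of about $t^2$. Each dyadic block of $\Psi$ has size $\sqrt t$ in $L^2$, which suggests $\|\vec w\|_{\H^s}\approx t^{1/2}(t^2)^s$.

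The lower bound in Theorem \ref{THM:1} concerns the running maximum, and \eqref{cond} is proved along $\mathcal T$. We do not know whether the corresponding limits hold along all times.

Several ingredients have precedents. The comparison with weighted Gaussian measures goes back to \cite{Tz,OTz}, and was extended to a damped stochastic wave equation with smoother noise by Forlano and Tolomeo \cite{FT}. Time-dependent measures replace an invariant measure in the work of Oh, Quastel, and Sosoe \cite{OQS} on the stochastic KdV equation. Burq and Thomann \cite{BTh} used a monotonicity property of Gibbs-type measures with a time-dependent coupling to prove almost sure scattering. Lemma \ref{LEM:cov} below is a form of Jarzynski's identity \cite{Jar}. The splitting into a typical Gaussian sample and a Cameron-Martin shift in Section \ref{SEC:4} plays the role of the variational representation in \cite{BG,GOTW}.

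\subsection{Renormalized energy}\label{SUBSEC:1.4}

Let $E_N=\pi_NL^2(\T^2;\R)$. We work with the truncated system
\begin{equation}\label{trunc}
du=v\,dt,\qquad dv=-\big(J^2u+\ind_{t\ge1/N}\,\pi_NH_3\big)dt+\pi_N\,dW
\end{equation}
for $X=(u,v)\in E_N^2$, with $X(0)=\pi_N(u_0,u_1)$. Here and below, $H_j$ without arguments stands for $H_j(u;\s_N(t))$. The delay $1/N$ makes $X(1/N)$ exactly Gaussian. We denote by $u_n,v_n$ the coordinates in a real orthonormal basis of sines and cosines, indexed by $n\in\Z^2$.

The linear part of \eqref{trunc} consists of independent oscillators, each with mean energy growing like the {\it temperature} $T=t/2$. We therefore set
\[
U(t,u)=\frac1{4T}\int_{\T^2}H_4\,dx .
\]
Given a smooth positive density $g(t,u,v)$, let $\rho=e^{-U}g$. We regard $-\log\rho$ as a {\it renormalized energy}. For $t\ge1/N$, the Fokker-Planck operator of \eqref{trunc} is $\LL=\LL_0+\pi_NH_3\cdot\nb_v$, where $\LL_0=-v\cdot\nb_u+J^2u\cdot\nb_v+\frac12\Delta_v$. The role of the time derivative of the energy is played by
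\begin{equation}\label{Q0}
Q:=\frac{\LL\rho-\dt\rho}{\rho}=\frac{\LL_0g-\dt g}{g}+\dt U+\int H_3\Big(\frac vT+\nb_v\log g\Big)dx .
\end{equation}

Fix $K\le N$. We take $g$ to be the density of the following centered Gaussian measure $\mu_t$ with independent modes. For $|n|_\infty\ge K$, the pair $(u_n,v_n)$ has the law of $\vec\Psi_n(t)$. For $|n|_\infty<K$, the variables $u_n$ and $p_n$, where $p=v-\frac{u}{2t}$, are independent with variances $T\jb n^{-2}$ and $T$. The density of a high mode solves the linear Fokker-Planck equation. For a low mode, differentiating $g_n=\frac{\jb n}{\pi t}\exp\big(-\frac1t(\jb n^2u_n^2+p_n^2)\big)$ gives $\LL_0g_n-\dt g_n=\frac{u_np_n}{2t^3}g_n$. Moreover,
\[
\zeta:=\frac vT+\nb_v\log g-\frac u{t^2}
\]
satisfies $\pi_K\zeta=0$. The variance $\wt\s=\E_{\mu_t}[u(x)^2]$ differs from $\s_N$ by
\begin{equation}\label{delta}
\dl(t):=\wt\s-\s_N=\sum_{|n|_\infty<K}\frac{\sin(2t\jb n)}{4\jb n^3}=O(1).
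\end{equation}
For a stationary field $\eta$ depending linearly on $(u,v)$, put
\[
\W(\eta)=\int H_3\,\eta\,dx-3\,\E_{\mu_t}[u(x)\eta(x)]\int H_2\,dx=\int\wick{u^3\eta}\,dx+3\dl\int\wick{u\eta}\,dx,
\]
where the Wick products are taken with respect to $\mu_t$.

Both $\dt U$ and the last term in \eqref{Q0} diverge as $N\to\infty$. Indeed,
\[
\dt U=-\frac Ut-\frac{3\s_N'}{t}\int H_2\,dx,\qquad uH_3=H_4+3\s_NH_2,\qquad \E_{\mu_t}[u\zeta]=\frac{\wt\s'}{t}-\frac{\wt\s}{t^2}.
\]
For the last identity, we used $\E_{\mu_t}[uv]=\frac12\wt\s'$ and $\E_{\mu_t}[u\,\nb_v\log g]=0$. When these are inserted in \eqref{Q0}, the divergent constants cancel and we obtain
\begin{equation}\label{Q1}
Q=\frac Ut+\mathcal R,\qquad
\mathcal R=\frac1{2t^3}\int\pi_Ku\,\pi_Kp\,dx+\frac3t\Big(\dl'-\frac\dl t\Big)\int H_2\,dx+\W(\zeta).
\end{equation}
Thus the counterterm that defines $U$ also renormalizes its time derivative, as in \cite{OTz}.

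Given $t_0>0$ and an initial value $B(t_0)$, define
\begin{equation}\label{BS}
B(t)=B(t_0)+\int_{t_0}^tQ(t',X(t'))\,dt',\qquad S(t)=B(t)-U(t,u(t)).
\end{equation}
One may think of $B$ as a pathwise free energy and of $S$ as a pathwise entropy relative to $\mu_t$. The coefficient of $U$ in \eqref{Q1} is exactly $1/t$, and this gives the {\it monotonicity formula}
\begin{equation}\label{mono}
\frac{d}{dt}\,\frac{B}{t}=-\frac{S}{t^2}+\frac{\mathcal R}{t}.
\end{equation}
Our key estimate is as follows.

\begin{theorem}\label{THM:3}
Let $0<t_0<1$. For each $N\ge2/t_0$, there is an event $\Omega_0$ with $\PP(\Omega_0)\ge1-C_0\sqrt{t_0}$, where $C_0$ depends only on the initial data, with the following property. Let $t_1$ be large, $\tau=\log t_1$, and $K=t_1^{10}\le N$. Then one can choose $B(t_0)$, finite on $\Omega_0$ and equal to $+\infty$ elsewhere, such that:

\textup{(i)} For all $t\ge t_0$ and all measurable $F\ge0$,
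\begin{equation}\label{ent}
\E\big[F(X(t))\,e^{-S(t)}\big]\le\int F\,d\mu_t .
\end{equation}

\textup{(ii)} On $\Omega_0$, outside an event of probability $O(t_1^{-c})$,
\[
\sup_{t_0\le t\le t_1}\frac{B(t)}{t}+\int_{t_0}^{t_1}\frac{|S(t)|}{t^2}\,dt\le C\tau^2 .
\]
The constants $c,C>0$ are independent of $N$ and $t_1$.
\end{theorem}

The bound on $B$ leads to the upper bounds in Theorems \ref{THM:1} and \ref{THM:2}. The bound on $S$ says that the entropy is of order $t\tau$ on average. This is the number of unstable modes at the top of the double well. We show that staying near the top requires a large entropy {\it per mode}, and condensation follows.

\subsection{Organization of the paper}

Section \ref{SEC:2} contains basic facts on Wick products and on \eqref{trunc}. In Section \ref{SEC:3}, we treat the initial time layer, where the Gaussian measures degenerate, and prove Theorem \ref{THM:3}\,(i). Part (ii) is proved in Section \ref{SEC:4}. We establish condensation for the truncated dynamics in Section \ref{SEC:5}, and we prove Theorems \ref{THM:1} and \ref{THM:2} in Section \ref{SEC:6}.

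\subsection{Notation}

We write $\|\cdot\|_q$ for the norm of $L^q(\T^2)$, $|A|$ for the measure of $A\subset\T^2$, $\pi_N^\perp=\mathrm{Id}-\pi_N$, and $\CC^\al=B^\al_{\infty,\infty}$. The projectors $\pi_N$ are uniformly bounded on $L^4$. We fix a radial $\chi\in C_c^\infty(\{|\xi|<1\};[0,1])$ with $\chi=1$ for $|\xi|\le\frac12$. The {\it spectrum} of a centered stationary field $Y$ is the function $n\mapsto\E|\ft Y(n)|^2$. Implicit constants never depend on $N$, $t_1$, $t$, or the sample.

\section{On Wick products and the truncated dynamics}\label{SEC:2}

We use the Wiener chaos estimate \cite[Theorem I.22]{Simon}: a polynomial $F$ of degree $k$ in Gaussian variables satisfies $\|F\|_{L^q}\le(q-1)^{k/2}\|F\|_{L^2}$ for $q\ge2$. Consequently,
\begin{equation}\label{chaos}
\E\exp\big(c_k|F/A|^{2/k}\big)\le C_k\qquad\text{whenever }\|F\|_{L^2}\le A .
\end{equation}
We also use the following standard product estimates \cite[Chapter 2]{BCD}, valid for $0<\eps\le\frac14$:
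\begin{equation}\label{prod}
\|f\,\Xi\|_{H^{-\eps}}\les\|f\|_{H^\eps}\|\Xi\|_{\CC^{-\eps/2}},\qquad
\|f_1f_2\|_{H^{1/2}}\les\prod_{i=1}^2\|f_i\|_{H^{3/4}},\qquad
\|f^3\|_{H^{1-\eps}}\les\|f\|_{H^1}^3 .
\end{equation}

\begin{lemma}\label{LEM:wick}
Let $1\le j\le4$ and $1\le M\le L$. Let $Y_1,\dots,Y_j$ be centered, jointly Gaussian, and jointly stationary fields with finitely many modes. Assume that their spectra are at most $(M+|n|)^{-2}$, and that the spectrum of $Y_1$ is at most $(L+|n|)^{-2}$. Then $\Xi=\wick{Y_1\cdots Y_j}$ satisfies, for $0<\al<1$,
\begin{equation}\label{wick}
\E\Big|\int f\,\Xi\,dx\Big|^2\les M^{2\al-2}\sum_n(L+|n|)^{-2\al}|\ft f(n)|^2 .
\end{equation}
Moreover, for $\eps>0$ there is $\theta>0$ such that $\E\|\Xi\|_{\CC^{-\eps}}^2\les L^{-\theta}$.
\end{lemma}

\begin{proof}
Let $c_i$ be the spectrum of $Y_i$. By Wick's theorem, the spectrum of $\Xi$ is at most $j!\,c_1*\cdots*c_j$. If $\theta_1,\theta_2<1<\theta_1+\theta_2$, then
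\[
\sum_k(M+|k|)^{-2\theta_1}(M+|n-k|)^{-2\theta_2}\les(M+|n|)^{2-2\theta_1-2\theta_2}.
\]
Write $c_i(n)\le M^{-2\kappa}(M+|n|)^{-2+2\kappa}$ with $j\kappa=1-\al$ and iterate. This bounds the convolution by $M^{2\al-2}(M+|n|)^{-2\al}$. It is also bounded by $M^{2\al-2}L^{-2\al}$. This is clear for $j=1$. For $j\ge2$, apply the first bound to $c_2*\cdots*c_j$ and use
\[
\sum_k(L+|k|)^{-2}(M+|n-k|)^{-2\al}\les L^{-2\al},
\]
which follows by separating $|n-k|\le L$ and applying H\"older's inequality to the rest. The two bounds give \eqref{wick}. Taking $\al$ close to $1$, we get $\E|J^{-\eps/2}\Xi(x)|^2\les L^{-\theta}$. The last claim then follows from the Wiener chaos estimate and Sobolev's embedding.
\end{proof}

We now assume $t\ge1/N$. For each continuous path of $W$, the system \eqref{trunc} defines a flow $\Phi_{t',t}$ on $E_N^2$, which is global both forward and backward in time. Indeed, all norms on $E_N$ are equivalent, so for a large constant $C_N$ the quantity $C_N+\frac12\|v-\pi_NW\|_2^2+\frac12\|Ju\|_2^2+\frac14\int H_4$ obeys a linear Gronwall inequality on bounded time intervals. The vector field is divergence free, so $\Phi_{t',t}$ preserves the Lebesgue measure.

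\begin{lemma}\label{LEM:approx}
Let $X=(u,v)$ solve \eqref{trunc} and set $w_N=u-\pi_N\Psi$. For all $t_1>0$ and $s<1$, $\vec w_N$ converges to $\vec w$ in $C([0,t_1];\H^s)$ in probability.
\end{lemma}

\begin{proof}
We may take $s=1-\eps\ge\frac34$. The function $w_N$ solves \eqref{eqw} with data $\pi_N(u_0,u_1)$, with $\wick{\Psi^j}$ replaced by $H_j(\pi_N\Psi;\s_N)$, and with $\ind_{t\ge1/N}\pi_N$ in front of the nonlinearity. The difference of the Wick powers for two cutoffs is a sum of Wick products, each having a factor supported at high frequencies. By Lemma \ref{LEM:wick}, $H_j(\pi_N\Psi;\s_N)\to\wick{\Psi^j}$ in $L^2(\Omega\times[0,t_1];\CC^{-\eps/2})$, and the limit does not depend on the shape of the cutoff. By \eqref{prod} and $H^s\subset L^6$, the nonlinearity in \eqref{eqw} is locally Lipschitz from $H^s$ to $H^{-\eps}$ and affine in the Wick powers. Duhamel's formula and Gronwall's inequality therefore give $\vec w_N\to\vec w$ along every subsequence on which the Wick powers converge almost surely.
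\end{proof}

The next lemma is our change-of-variable formula.

\begin{lemma}\label{LEM:cov}
Let $t\ge t'\ge1/N$, let $\rho>0$ be smooth on $[t',t]\times E_N^2$, and let $Q=(\LL\rho-\dt\rho)/\rho$. Suppose that $B(t')\in(-\infty,\infty]$ is determined by the noise up to time $t'$ and that
\[
\E\big[F(X(t'))e^{-B(t')}\big]\le\int F(X)\rho(t',X)\,dX\qquad\text{for all measurable }F\ge0 .
\]
Then the same inequality holds at time $t$, with $B(t)=B(t')+\int_{t'}^tQ(r,X(r))\,dr$.
\end{lemma}

\begin{proof}
The flow $\Phi_{t',t}$ is independent of the noise up to time $t'$. Hence $\E[F(X(t))e^{-B(t)}]$ is at most
\[
\E\int F(\Phi_{t',t}x)\,e^{-\int_{t'}^tQ(r,\Phi_{t',r}x)dr}\rho(t',x)\,dx=\int F(y)\,\E\big[\mathcal M^y_{t-t'}\big]\,dy,
\]
where we changed variables and set
\[
\mathcal M^y_r=\rho(t-r,Y_r)\exp\Big(-\int_0^rQ(t-r',Y_{r'})\,dr'\Big),\qquad Y_r=\Phi_{t-r,t}^{-1}\,y .
\]
The process $Y_r$ solves the equation with the opposite drift, driven by the Brownian motion $W(t-r)-W(t)$. Its generator is thus $\LL$, evaluated at time $t-r$. By It\^o's formula and $\LL\rho-\dt\rho-Q\rho=0$, the process $\mathcal M^y$ is a positive local martingale. Therefore $\E[\mathcal M^y_{t-t'}]\le\rho(t,y)$.
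\end{proof}

\section{Weighted Gaussian measures and the initial layer}\label{SEC:3}

Let $z$ be the solution to $\dt^2z+J^2z=0$ with data $\pi_N(u_0,u_1)$. Let $\mu^0_t$ be the law of $\vec z(t)+\pi_N\vec\Psi(t)$ and let $g^0$ be its density, so that $\dt g^0=\LL_0g^0$. With $\vartheta=t\jb n$, the covariance matrix of $T^{-1/2}(\jb n\Psi_n,\dt\Psi_n)$ is
\begin{equation}\label{cov}
A=\begin{pmatrix}1-\frac{\sin2\vartheta}{2\vartheta}&\frac{\sin^2\vartheta}{\vartheta}\\[1mm]\frac{\sin^2\vartheta}{\vartheta}&1+\frac{\sin2\vartheta}{2\vartheta}\end{pmatrix},
\qquad\text{with eigenvalues }1\pm\frac{|\sin\vartheta|}{\vartheta}.
\end{equation}
Set $y=u-z$ and $\eta=T^{-1}(v-\dt z)+\nb_v\log g^0$. Under $\mu_t^0$,
\[
T\,\E[\eta_n^2]=A_{22}-2+(A^{-1})_{22}=\Big(1-\frac{\sin2\vartheta}{2\vartheta}\Big)\frac{\sin^2\vartheta}{\vartheta^2-\sin^2\vartheta}\les\frac1{1+\vartheta^2}.
\]
Hence, for all $t>0$,
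\begin{equation}\label{spec}
\text{the spectra of $t^{-1/2}y$ and $t^{3/2}\eta$ are }O\big((t^{-1}+\jb n)^{-2}\big).
\end{equation}

For short times, we use the weight $U^0=U-\frac1{4T}\int z^4dx$ and the measure $\rho^0_t=e^{-U^0}\mu_t^0$. Let $Q^0$ be given by \eqref{Q0} with $(U^0,g^0)$ in place of $(U,g)$.

\begin{lemma}\label{LEM:short}
For $0<t\le1$, uniformly in $N$,
\[
\|U^0\|_{L^2(\mu^0_t)}\les t^{1/2},\qquad\|Q^0\|_{L^2(\mu^0_t)}\les t^{-1/2},\qquad\|e^{-U^0}\|_{L^2(\mu^0_t)}\les1 .
\]
\end{lemma}

\begin{proof}
Write $\wick{y^j}=H_j(y;\s_N)$. We have $\E_{\mu_t^0}[y\eta]=\s_N'/t$. Therefore the term containing $\s_N'$ in $\dt U^0$ is exactly the one that Wick orders $H_3\,\eta$, and
\begin{align*}
U^0&=\frac1{4T}\sum_{j=1}^4\binom4j\int z^{4-j}\wick{y^j}\,dx,\\
Q^0&=-\frac{U^0}{t}+\frac1T\sum_{j=1}^3\binom3j\int z^{3-j}\dt z\,\wick{y^j}\,dx+\sum_{j=0}^3\binom3j\int z^{3-j}\wick{y^j\eta}\,dx .
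\end{align*}
For $M=L=1/t$ and $\al=\frac12$, the right-hand side of \eqref{wick} is at most $\min(t^2\|f\|_2^2,\,t\|f\|_{H^{-1/2}}^2)$. The powers of $z$ are bounded in $L^2$, and $z^{3-j}\dt z$ is bounded in $L^{4/3}\subset H^{-1/2}$. The first two estimates now follow from \eqref{spec}.

For the third, we use Nelson's argument \cite{Nelson}. The term $j=1$ in $U^0$ is Gaussian with bounded variance. Let $V$ be the sum of the other terms. For $L\ge2$, let $V_L$ be the same sum with $\wick{y^j}$ replaced by $H_j(\pi_Ly;\s)$, where $\s=\E[(\pi_Ly)^2]\les t\log L$. Lemma \ref{LEM:wick} gives $\|V-V_L\|_{L^2(\mu_t^0)}\les L^{-1/2}$. For real $z$ and $y$,
\[
\tfrac32z^2H_2(y;\s)+zH_3(y;\s)+\tfrac14H_4(y;\s)\ge\tfrac1{12}y^4-3\s(z^2+y^2)\ge-3\s z^2-27\s^2 .
\]
Thus $V_L\ge-C\log^2L$. For large $r$, choose $L$ with $C\log^2L=r/2$. Then \eqref{chaos} gives $\mu_t^0(V<-r)\les\exp(-c\,r^{1/2}L^{1/4})$, which decays faster than any exponential of $r$.
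\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:3}\,\textup{(i)}]
The law of $X(1/N)$ is $\mu^0_{1/N}$. By Lemma \ref{LEM:short}, the event $\Omega'=\{U^0(1/N,u(1/N))\le1\}$ has probability $1-O(1/N)$. Apply Lemma \ref{LEM:cov} to $\rho^0$, with initial value $1$ on $\Omega'$ and $+\infty$ elsewhere. With $I(t)=\int_{1/N}^t|Q^0(r,X(r))|dr$, we obtain
\begin{equation}\label{A1}
\E\big[\ind_{\Omega'}F(X(t))e^{-I(t)}\big]\le e\int F\,d\rho_t^0 .
\end{equation}
Take $F=|Q^0|$ and integrate in time. By Lemma \ref{LEM:short}, $\E[\ind_{\Omega'}(1-e^{-I(t_0)})]\les\sqrt{t_0}$. Hence $\Omega_0=\Omega'\cap\{I(t_0)\le1\}$ has the required probability, and
\begin{equation}\label{A2}
\E\big[\ind_{\Omega_0}F(X(t_0))\big]\le e^2\int F\,d\rho^0_{t_0}.
\end{equation}
On $\Omega_0$, define
\[
B(t_0)=2+\frac{1}{2t_0}\int z(t_0)^4dx+\log\frac{g^0}{g}(t_0,X(t_0)).
\]
Then \eqref{A2} is the hypothesis of Lemma \ref{LEM:cov} for $\rho=e^{-U}g$ at time $t_0$. Its conclusion, applied to $Fe^{U}$, is \eqref{ent}.
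\end{proof}

From now on, constants may depend on $t_0$. We claim that
\begin{equation}\label{B0}
\PP\big(\Omega_0\cap\{B(t_0)>\tau^2\}\big)\les t_1^{-c}.
\end{equation}
Under $\mu^0_{t_0}$, the function $\log(g^0/g)$ is a sum over $n$ of independent polynomials of degree at most two. For both measures, the covariance matrices normalized as in \eqref{cov} are uniformly positive definite and equal $\mathrm{Id}+O(\jb n^{-1})$. They coincide for $|n|_\infty\ge K$. Hence the $n$th term has mean and variance $O\big(\jb n^{-2}\ind_{|n|_\infty<K}+\jb n^2z_n^2+(\dt z_n)^2\big)$. It follows that $\|\log(g^0/g)\|_{L^2(\mu^0_{t_0})}\les\tau$. Now \eqref{B0} follows from \eqref{chaos} with $k=2$, \eqref{A2}, and Lemma \ref{LEM:short}.

\section{Renormalized energy estimate}\label{SEC:4}

Fix $0<\eps<\frac1{100}$. Constants may also depend on $\eps$, and $o(1)$ refers to $t_1\to\infty$. For $t_0\le t\le2t_1$, set
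\begin{equation}\label{param}
\ld=\tau^{1/200},\qquad M=\ld^4\sqrt{\lceil t\rceil\tau},\qquad\nu=\sum_{|n|_\infty<M}\jb n^{-2}=2\pi\log M+O(1).
\end{equation}
Note that $\nu\les\tau$ and $M<K$. We write $(\wt u,\wt v)=T^{-1/2}(u,v)$.

\subsection{Consequences of the entropy inequality}

We first define a set of typical samples. Let $\Delta_0$ be the Fourier multiplier $\chi(n/M)$ and, for $i\ge1$, let $\Delta_i$ be the multiplier $\chi(2^{-i}n/M)-\chi(2^{1-i}n/M)$. For $(Y,Z)\in E_N^2$, put
\[
\psi=\pi_M^\perp Y,\qquad\Xi_j=H_j(\psi;\wt\s/T-\nu).
\]
Let $\mathcal A_t$ be the set of $(Y,Z)$ such that, for $1\le j\le4$,
\begin{equation}\label{typ}
\frac{\|\pi_M(Y,Z)\|_{\H^1}}{M}+\frac{\|\pi_{t_1^3}(Y,Z)\|_{\H^0}}{\sqrt\tau}+\|\Xi_j\|_{\CC^{-\eps/2}}+\sup_{i\ge0}2^{-i/4}\|\Delta_i\Xi_j\|_8<C_1 .
\end{equation}
When $(Y,Z)=(\wt u,\wt v)$ is sampled from $\mu_t$, each term in \eqref{typ} has bounded expectation. For the last two, use Lemma \ref{LEM:wick}: with $L=M$ and $\al=\frac78$, it gives $\E|\Delta_i\Xi_j(x)|^2\les2^{i/4}$, and hence $\E\|\Delta_i\Xi_j\|_8\les2^{i/8}$. We fix $C_1$ so that $\mathcal A_t$ has probability at least $\frac12$.

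We shall use five functionals $\Phi_i(t,u,v)$, each of which satisfies
\begin{equation}\label{expm}
\int e^{\Phi_i}d\mu_t\les1 .
\end{equation}
With $c$ small and $C$ large, the first three are
\[
\Phi_1=c\,\dist_{\H^1}\big((\wt u,\wt v),\mathcal A_t\big)^2,\qquad
\Phi_2=\frac1t\Big|\int\pi_Ku\,\pi_Kp\,dx\Big|-C\tau,\qquad
\Phi_3=c\,\big|K^{1/2}\W(\zeta)\big|^{1/2}.
\]
For $\Phi_1$, the bound \eqref{expm} is Gaussian concentration in the form $\int e^{\dist(\cdot,A)^2/4}d\gamma\le1/\gamma(A)$, where $\gamma$ is a standard Gaussian measure \cite{Mau}. It applies because the covariance of $(\jb n\wt u_n,\wt v_n)$ is uniformly bounded. For $\Phi_2$, use
\[
\int\exp\Big(\pm\frac1t\int\pi_Ku\,\pi_Kp\,dx\Big)d\mu_t=\prod_{|n|_\infty<K}\Big(1-\frac1{4\jb n^2}\Big)^{-1/2}\le K^C .
\]
For $\Phi_3$, note that $t^{3/2}\zeta$ has spectrum $O((K+|n|)^{-2})$ by \eqref{spec}. Lemma \ref{LEM:wick} then gives $\|\W(\zeta)\|_{L^2(\mu_t)}\les K^{-1/2}$, and we apply \eqref{chaos}. The functionals $\Phi_4$ and $\Phi_5$ are defined in \eqref{Phi4} and \eqref{Phi5}, and play no role in this section.

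On $\Omega_0$, set
\[
R(t)=\max_{1\le i\le5}\big(\Phi_i(t,X(t))-S(t)\big)_+,\qquad\Sigma(t)=S(t)+R(t).
\]
Then $\Sigma\ge\Phi_i$ for all $i$, and in particular $\Sigma\ge0$. By \eqref{ent} and \eqref{expm}, $\E[\ind_{\Omega_0}e^{R(t)}]\les1$. Together with \eqref{B0}, this shows that on $\Omega_0$, outside an event of probability $O(t_1^{-c})$,
\begin{equation}\label{good}
B(t_0)\le\tau^2\qquad\text{and}\qquad\int_{t_0}^{2t_1}e^{R(t)}dt\le t_1^2 .
\end{equation}
We assume \eqref{good} from now on. Call $t$ {\it regular} if $R(t)\le300\tau$. Then
\begin{equation}\label{irr}
\int_{\{t\text{ not regular}\}}(1+R(t))^{10}dt\le t_1^{-100}.
\end{equation}
Every integrand in the time integrals below is $O(t_1^{20}(1+R)^{10})$. Irregular times therefore contribute $O(t_1^{-80})$, and we omit them without further mention.

\subsection{Expansion of the potential energy}

Since $\Phi_1\le\Sigma$, at each time we can write
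\begin{equation}\label{dec}
(\wt u,\wt v)=(Y,Z)+(h_0,h_1),\qquad(Y,Z)\in\overline{\mathcal A_t},\qquad\|(h_0,h_1)\|_{\H^1}^2\les\Sigma .
\end{equation}
Set $\phi=\pi_MY+h_0$, so that $\wt u=\phi+\psi$, and
\[
\EE=\tau^2+\|\phi\|_4^4+\Sigma/t .
\]
Then $\|\phi\|_{H^1}\les M+\Sigma^{1/2}\les M\EE^{1/2}$, and
\begin{equation}\label{binom}
H_k(u;\wt\s)=T^{k/2}\sum_{j=0}^k\binom kjH_{k-j}(\phi;\nu)\,\Xi_j,\qquad\Xi_0=1 .
\end{equation}

\begin{lemma}\label{LEM:dual}
For $1\le j\le4$ and smooth $F$,
\[
\Big|\int F\,\Xi_j\,dx\Big|\les\ind_{j\ge2}\|F\|_{4/3}+\|F\|_{4/3}^{1/2}\big(M^{-1}\|\nb F\|_1\big)^{1/2}.
\]
Moreover,
\begin{align}
\frac Ut&=\frac18\|\phi^2-3\nu\|_2^2-\frac34\nu^2+O(\EE^{7/8}),\label{U}\\
\frac1T\int H_2\,dx&=\|\phi\|_2^2-\nu+O(\EE^{3/8}).\label{H2}
\end{align}
\end{lemma}

\begin{proof}
Write $\int F\,\Xi_j=\sum_i\int\wt\Delta_iF\,\Delta_i\Xi_j$ with slightly enlarged multipliers $\wt\Delta_i$. The term $i=0$ is $O(\|F\|_{4/3})$, and it vanishes for $j=1$ because $\Delta_0\psi=0$. For $i\ge1$,
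\[
\|\wt\Delta_iF\|_{8/7}\le\|\wt\Delta_iF\|_{4/3}^{1/2}\|\wt\Delta_iF\|_1^{1/2}\les2^{-i/2}\|F\|_{4/3}^{1/2}\big(M^{-1}\|\nb F\|_1\big)^{1/2}.
\]
The first claim follows from \eqref{typ}.

For $F=H_k(\phi;\nu)$ with $k\le3$, we have $\|F\|_{4/3}\les\EE^{3/4}$ and $M^{-1}\|\nb F\|_1\les\EE$. For $k\le1$, these bounds improve to $\EE^{1/4}$ and $\EE^{1/2}$. Now use \eqref{binom}, the identity $H_4(\phi;\nu)=(\phi^2-3\nu)^2-6\nu^2$, and
\[
H_2=H_2(u;\wt\s)+\dl,\qquad H_4=H_4(u;\wt\s)+6\dl H_2(u;\wt\s)+3\dl^2 .\qedhere
\]
\end{proof}

\subsection{Integration of the monotonicity formula}

Since $|S|\le\Sigma+R$, Theorem \ref{THM:3}\,(ii) is contained in the next statement.

\begin{proposition}\label{PROP:en}
Assume \eqref{good}. Then $B(t)\les t\tau^2$ and $\EE\les\tau^2+R$ on $[t_0,2t_1]$, and
\begin{equation}\label{diss}
\int_{t_0}^{t_1+1}\frac{\Sigma(t)}{t^2}\,dt\les\tau^2 .
\end{equation}
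In particular, at regular times,
\begin{equation}\label{reg}
\|\phi\|_4\les\sqrt\tau,\qquad\Sigma+\|\phi\|_{H^1}^2\les t\tau^2 .
\end{equation}
\end{proposition}

\begin{proof}
Let $G=B/t$. Since $G+R/t=\Sigma/t+U/t$, the expansion \eqref{U} gives $G+R/t\ge c\,\EE-C\tau^2$. Hence
\begin{equation}\label{coer}
\EE\les\tau^2+G_++R\qquad\text{and}\qquad G\ge-C(\tau^2+R).
\end{equation}
We estimate the three terms of $\mathcal R$ in \eqref{Q1} by $\Phi_2\le\Sigma$, by \eqref{H2}, and by $\Phi_3\le\Sigma$, respectively:
\[
|\mathcal R|\les t^{-2}(\tau+\Sigma)+(1+|\dl'|)\,\EE^{1/2}+K^{-1/2}\Sigma^2 .
\]
Since $\Sigma\le t\EE$ and $\EE^{1/2}\le\EE/\tau$, the formula \eqref{mono} yields
\begin{equation}\label{gron}
G'+\frac\Sigma{t^2}\les\frac R{t^2}+a(t)\,\EE+t_1^{-4}\EE^2,\qquad a(t)=\frac1{t^2}+\frac{1+|\dl'(t)|}{t\tau}.
\end{equation}

We claim that $\int_{t_0}^{2t_1}a\,dt\les1$. It suffices to bound $\dl'$ in $L^2$ on unit intervals. Let $\chi_1\ge\ind_{[0,1]}$ be a Schwartz function on $\R$ whose Fourier transform has compact support. By \eqref{delta}, uniformly in $t'$ and $K$,
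\[
\int\chi_1(t-t')|\dl'(t)|^2dt\les\sum_{|\jb n-\jb{n'}|\le C}\jb n^{-2}\jb{n'}^{-2}\les\sum_n\jb n^{-3}<\infty .
\]

As long as $G\le t_1$, the last term in \eqref{gron} is $O(t_1^{-2})$ at regular times, by \eqref{coer}. Therefore, as long as $G\le t_1$,
\[
G(t)+\int_{t_0}^t\frac{\Sigma}{t'^2}\,dt'\le C\tau^2+C\int_{t_0}^ta\,G_+\,dt' .
\]
Gronwall's inequality and continuity give $G\les\tau^2$ on $[t_0,2t_1]$. To obtain \eqref{diss}, evaluate the last display at a regular time in $[t_1+1,2t_1]$ and use the lower bound in \eqref{coer}.
\end{proof}

\section{Condensation}\label{SEC:5}

In this section, $t\ge t_1^\eps$, so that $\nu\sim\tau$. Set
\[
m=\sqrt{3T\nu}\sim\sqrt{t\tau},\qquad\ell=\ld\,(\lceil t\rceil\tau)^{-1/2}.
\]
Then $M\sim\ld^4m$, $m\ell\sim\ld$, and $M\ell=\ld^5$. Let $\Pi$ be the Fourier multiplier $\chi(2n/m)$, and let $\Gamma=(m^2+\Delta)^{1/2}$ on the range of $\Pi$. Near $u=0$, the dynamics is close to $\dt^2u=\Gamma^2u$. Its unstable coordinate is
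\[
\beta_t(u,v)=m^{-1}\Pi(\wt v+\Gamma\wt u).
\]
A solution can stay near $u=0$ only if $\beta_t$ is small. We first show that this is unlikely under $\mu_t$.

\begin{lemma}\label{LEM:small}
Let $q=\lfloor m/8\rfloor$ and $\kappa=2\ld^{-1/2}$. If $C$ is large, then
\begin{equation}\label{Phi4}
\Phi_4=q^2\Big(\log(1/\kappa)\,\big|\{x:|\beta_t(x)|\le\kappa\}\big|-C\Big)
\end{equation}
satisfies \eqref{expm}. For $t<t_1^\eps$, we set $\Phi_4=0$.
\end{lemma}

\begin{proof}
Condition on $u$. Then $\beta_t$ is a fixed function plus $m^{-1}\Pi\xi_0$, where $\xi_0$ is a spatial white noise. Fix $x$ and consider the values of $\Pi\xi_0$ at the $q^2$ points of $x+\frac{2\pi}q\Z^2$. Their covariance matrix is circulant, with eigenvalues $q^2\sum_{n\equiv n_0\,(\mathrm{mod}\,q)}\chi(2n/m)^2$. Every residue class meets $\{|n|\le m/4\}$, so these eigenvalues are at least $q^2$. Thus the values of $\beta_t$ at these points are independent Gaussian variables of variance $q^2/m^2\sim1$, plus an independent vector. Let $\mathcal N(x)$ be the number of these points at which $|\beta_t|\le\kappa$. Conditioning also on the independent vector, we get $\E[\kappa^{-\mathcal N(x)}]\le e^{Cq^2}$. Since $\int\mathcal N(x)dx=q^2|\{|\beta_t|\le\kappa\}|$, Jensen's inequality completes the proof.
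\end{proof}

By Doob's inequality and Gaussian concentration, outside an event of probability $O(t_1^{-1})$,
\begin{equation}\label{noise}
\|\pi_M(W(t)-W(t'))\|_2\le\tau M\qquad\text{whenever }\lceil t\rceil=\lceil t'\rceil\le2t_1 .
\end{equation}
We assume this as well. Call $t\in[t_1^\eps,t_1]$ {\it calm} if it is regular, $\lceil t+\ell\rceil=\lceil t\rceil$, and
\begin{equation}\label{calm}
\Sigma(t)+\frac1\ell\int_t^{t+\ell}\Sigma(t')\,dt'\le t\tau\sqrt{\log\tau}.
\end{equation}
By \eqref{diss}, \eqref{irr}, and the inequality of Chebyshev,
\begin{equation}\label{most}
\int_{t_1^\eps}^{t_1}\ind_{\{t\text{ not calm}\}}\frac{dt}t\les\frac{\tau}{\sqrt{\log\tau}} .
\end{equation}

\begin{proposition}\label{PROP:cond}
At every calm time, $\big\||\pi_M\wt u|-\sqrt{3\nu}\big\|_2=o(\sqrt\tau)$.
\end{proposition}

\begin{proof}
Let $t_*$ be calm and let $T_*=t_*/2$. We freeze $m,\Pi,\Gamma$ at $t_*$; the parameters $M,\nu,\ell$ are constant on $[t_*,t_*+\ell]$. On this interval, set
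\[
\varphi=T_*^{-1/2}\pi_Mu,\qquad\beta=m^{-1}T_*^{-1/2}\,\Pi\big(v-W+W(t_*)+\Gamma u\big),
\]
and write $\varphi_*=\varphi(t_*)$ and $\beta_*=\beta(t_*)=\beta_{t_*}(X(t_*))$. By \eqref{reg}, $\|\varphi\|_4\les\sqrt\tau$ at regular times. By \eqref{dec} and \eqref{calm},
\begin{equation}\label{grad}
\|\nb_{t,x}\varphi(t_*)\|_2^2+\frac1\ell\int_{t_*}^{t_*+\ell}\|\nb_{t,x}\varphi\|_2^2\,dt\les M^2 .
\end{equation}

\medskip\noindent
{\bf Step 1: the equation for $\beta$.}
By \eqref{binom}, we have $H_3=(\pi_Mu)^3-3T\nu\,\pi_Mu+3\dl u+T^{3/2}\mathfrak r$, where
\[
\mathfrak r=\phi^3-(\pi_M\phi)^3-3\nu\,\pi_M^\perp\phi+3(\phi^2-\nu)\psi+3\phi\,\Xi_2+\Xi_3 .
\]
We claim that, at regular times,
\begin{equation}\label{rem}
\|\Pi\mathfrak r\|_1\les\tau\ld^{-2}\big(1+\Sigma^{1/2}/m\big).
\end{equation}
First, $\Pi\pi_M^\perp=0$, and $\|\phi^3-(\pi_M\phi)^3\|_1\les\|\phi\|_4^2\|\pi_M^\perp h_0\|_2\les\tau\Sigma^{1/2}/M$. For the other terms, we test against $f$ with $\|f\|_\infty\le1$ and use Lemma \ref{LEM:dual}, noting that $\|\nb\Pi f\|_\infty\les m$. The function $F=(\phi^2-\nu)\Pi f$ satisfies $\|F\|_{4/3}\les\tau$ and
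\[
M^{-1}\|\nb F\|_1\les\tau m/M+\sqrt\tau\big(1+\Sigma^{1/2}/M\big)\les\tau\ld^{-4}\big(1+\Sigma^{1/2}/m\big).
\]
Since it is paired with $\Xi_1=\psi$, its contribution is acceptable. In the same way, the last two terms of $\mathfrak r$ contribute $O(\sqrt\tau(1+\Sigma^{1/2}/m))$. This proves \eqref{rem}.

Since $m^2=3T_*\nu$, the system \eqref{trunc} gives
\begin{equation}\label{eqb}
\dt\beta=\Gamma\beta-\frac m{3\nu}\Pi(\varphi^3)+m\,\mathfrak f,
\end{equation}
where
\[
\mathfrak f=m^{-2}T_*^{-1/2}\,\Pi\Big[\Gamma(W-W(t_*))-\big(1+3\dl+3(T_*-T)\nu\big)u-T^{3/2}\mathfrak r\Big].
\]
By \eqref{noise} and \eqref{reg}, the first two terms of $\mathfrak f$ are $O(t_1^{-\eps/4})$ in $L^2$ at regular times. Hence $\|\mathfrak f\|_1\les\ld^{-2}(1+\Sigma^{1/2}/m)$ at such times.

\medskip\noindent
{\bf Step 2: solving \eqref{eqb} backward in time.}
Choose $\ell'\in[\ell/2,\ell]$ such that $t_*+\ell'$ is regular. Then $\|\beta(t_*+\ell')\|_2\les\tau$, and
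\[
\beta_*=e^{-\ell'\Gamma}\beta(t_*+\ell')+m\int_0^{\ell'}e^{-r\Gamma}\Big[\frac{\Pi(\varphi^3)}{3\nu}-\mathfrak f\Big](t_*+r)\,dr .
\]
On functions with frequencies in $\{|n|\le m/2\}$, the operator $e^{-r\Gamma}$ has norm $O(e^{-mr/2})$ in $L^1$. The first term is therefore $O(\tau e^{-c\ld})$. By Cauchy-Schwarz and \eqref{calm}, the contribution of $\mathfrak f$ is $O\big(\ld^{-2}(\ld\sqrt{\log\tau})^{1/2}\big)$ in $L^1$.

View functions on $\T^2$ as periodic functions on $\R^2$, and write $me^{-r\Gamma}\Pi f(x)=\int_{\R^2}k(r,y)f(x+y)\,dy$. For every $j$,
\[
|k(r,y)|\les_jm^3e^{-mr/2}\jb{my}^{-j},\qquad\int_{\R^2}k(r,y)\,dy=me^{-mr}.
\]
Let $\QQ=[0,\ell']\times[-\ell,\ell]^2$. Since $m\ell\sim\ld$ is a power of $\tau$, we have $\int_\QQ k=1+O(\tau^{-1})$, and the integral of $|k|$ over $|y|_\infty>\ell$ is $O(\tau^{-1})$. We conclude that
\begin{equation}\label{repr}
\beta_*(x)=\frac1{3\nu}\int_\QQ k(r,y)\,\varphi^3(t_*+r,x+y)\,dr\,dy+\mathfrak e(x),\qquad\|\mathfrak e\|_1\les\ld^{-1}.
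\end{equation}

\medskip\noindent
{\bf Step 3: $\varphi_*$ is close to $0$ or $\pm\sqrt{3\nu}$.}
By \eqref{grad}, for $(r,y)\in\QQ$,
\begin{equation}\label{osc}
\|\varphi(t_*+r,\cdot+y)-\varphi_*\|_2\les M\ell=\ld^5 .
\end{equation}
Since $\|\varphi\|_4^2\les\nu$ at regular times, \eqref{repr} gives $\|\beta_*-\varphi_*^3/(3\nu)\|_1\les\ld^5$. On the other hand, $\beta_*=m^{-1}\Pi\,\dt\varphi(t_*)+m^{-1}\Gamma\Pi\varphi_*$, and the symbol of $m^{-1}\Gamma\Pi-1$ is $O(|n|/m)$. Hence $\|\beta_*-\varphi_*\|_2\les M/m\les\ld^4$. For real $b$, we have $|b^3/(3\nu)-b|\ge\frac12\dist(b,\{0,\pm\sqrt{3\nu}\})$. Therefore,
\begin{equation}\label{three}
\big|\big\{\dist\big(\varphi_*,\{0,\pm\sqrt{3\nu}\}\big)>\ld^6\big\}\big|\les\ld^{-1}.
\end{equation}

\medskip\noindent
{\bf Step 4: the value $0$ is rare.}
Set
\[
\overline\varphi(x)=\fint_\QQ\varphi(t_*+r,x+y)\,dr\,dy,\qquad
\omega(x)=\ell\bigg(\fint_\QQ|\nb_{t,x}\varphi(t_*+r,x+y)|^2\,dr\,dy\bigg)^{1/2}.
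\]
By \eqref{grad} and \eqref{osc}, $\|\overline\varphi-\varphi_*\|_2+\|\omega\|_2\les\ld^5$. Thus, outside a set of measure $O(\ld^{-1/2})$,
\[
|\overline\varphi-\varphi_*|+\omega\le\ld^6\qquad\text{and}\qquad|\mathfrak e|\le\ld^{-1/2}.
\]
Let $x$ be such a point, and suppose that $|\varphi_*(x)|\le\ld^6$. The Sobolev-Poincar\'e inequality on the three-dimensional box $\QQ$ gives
\[
\fint_\QQ|\varphi(t_*+r,x+y)|^3\,dr\,dy\les|\overline\varphi(x)|^3+\omega(x)^3\les\ld^{18}.
\]
The first term in \eqref{repr} is then $O((m\ell)^3\ld^{18}/\tau)=O(\ld^{21}/\tau)$, and so $|\beta_*(x)|\le\kappa$. By $\Phi_4\le\Sigma$ and \eqref{calm},
\[
\big|\{|\varphi_*|\le\ld^6\}\big|\les\ld^{-1/2}+\frac{1+\Sigma(t_*)/m^2}{\log\tau}\les\frac1{\sqrt{\log\tau}} .
\]
Together with \eqref{three}, this shows that $\big||\varphi_*|-\sqrt{3\nu}\big|\le\ld^6$ outside a set of measure $o(1)$. Since $\|\varphi_*\|_4\les\sqrt\tau$, H\"older's inequality completes the proof.
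\end{proof}

We record two consequences. At a calm time, $\|\pi_M^\perp\phi\|_2\les\Sigma^{1/2}/M\le1$. Hence \eqref{H2} gives
\begin{equation}\label{mass}
\frac1T\int H_2\,dx=2\nu+o(\tau)\ \text{ at calm times},\qquad\frac1T\int H_2\,dx=O(\tau)\ \text{ at regular times}.
\end{equation}
Next, at a calm time, \eqref{grad} gives $\|(\pi_M-\pi_{\sqrt{t\log t}})\wt u\|_2\les\ld^4$, and \eqref{param} gives $3T\nu=(\frac{3\pi}2+o(1))\,t\log t$. Let $\mathcal D_N$ be the quantity in \eqref{cond} for the solution to \eqref{trunc}. Then $\mathcal D_N=o(1)$ at calm times. By \eqref{most}, for large $t_1$,
\begin{equation}\label{F3}
\int_2^{t_1}\min(1,\mathcal D_N(t))\,\frac{dt}t\le2\eps\tau .
\end{equation}

\section{Proofs of Theorems \ref{THM:1} and \ref{THM:2}}\label{SEC:6}

By Lemma \ref{LEM:approx}, we may shrink $\Omega_0$, losing probability at most $\sqrt{t_0}$, so that $\|\vec w_N\|_{C([0,t_0];\H^{1-\eps})}\le C$ on $\Omega_0$. The free wave group is unitary on $\H^0$, and applying it backward to $\pi_{t_1^3}\vec\Psi$ yields a Gaussian martingale. By Doob's inequality and Gaussian concentration, outside an event of probability $O(t_1^{-1})$,
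\begin{equation}\label{Psi}
\sup_{t\le t_1}\|\pi_{t_1^3}\vec\Psi(t)\|_{\H^0}\les\sqrt{t_1\tau}.
\end{equation}
We assume \eqref{good}, \eqref{noise}, and \eqref{Psi}. Throughout, $\frac14\le s\le1-\eps$.

\subsection{The upper bound}

Let $t\le t_1$ be regular. By \eqref{binom},
\[
H_3=T^{3/2}\big[\phi^3-3\nu\phi+3(\phi^2-\nu)\psi+3\phi\,\Xi_2+\Xi_3\big]+3\dl\sqrt T(\phi+\psi).
\]
By \eqref{reg} and \eqref{prod}, we have $\|\phi^3\|_{H^{1-\eps}}\les t_1^{3/2}\tau^3$, and hence $\|\pi_{t_1^2}^\perp(\phi^3)\|_{H^{-\eps}}\les1$. Interpolation between $L^2$ and $H^{1/2}$ gives $\|\phi\|_{H^\eps}+\|\phi^2\|_{H^\eps}\les t_1^{3\eps}$. Using \eqref{prod} and \eqref{typ}, we obtain
\begin{equation}\label{force}
\|\pi_{t_1^2}^\perp H_3\|_{H^{-\eps}}\les t_1^{3/2+3\eps},\qquad\|H_3\|_{H^{-\eps}}\les t_1^4 .
\end{equation}
Since $\dt^2w_N+J^2w_N=-\pi_NH_3$ for $t\ge t_0$, Duhamel's formula gives
\begin{equation}\label{high}
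\sup_{t\le t_1}\|\pi_{t_1^2}^\perp\vec w_N\|_{\H^{1-\eps}}\les t_1^{5/2+3\eps},\qquad\sup_{t\le t_1}\|\vec w_N\|_{\H^{1-\eps}}\les t_1^5 .
\end{equation}
In particular, $\|\pi_{t_1^2}^\perp\vec w_N\|_{\H^s}\les t_1^{1/2+2s+5\eps}$ and $\|\pi_{t_1^3}^\perp w_N\|_2\les1$.

For the low frequencies, we compare $u$ and $\Psi$ directly. At regular times, $\|h_0\|_2\le\|\phi\|_2+\|\pi_MY\|_2\les\sqrt\tau$ and $\|h_1\|_2\les\sqrt{t_1}\,\tau$. By \eqref{typ}, \eqref{dec}, and \eqref{Psi},
\[
\|\pi_{t_1^3}w_N\|_2\les\sqrt{t_1\tau},\qquad\|\pi_{t_1^2}\vec w_N\|_{\H^s}\les t_1^{2s}\sqrt{t_1\tau}+t_1\tau .
\]
The last term is acceptable because $s\ge\frac14$. By \eqref{irr}, every $t\in[t_0,t_1]$ is within $2t_1^{-100}$ of a regular time in $[t_0,t_1]$. By the equation, \eqref{force}, and \eqref{high}, $\pi_{t_1^3}\vec w_N$ changes by $O(1)$ in $\H^1$ over such an interval. Hence, for large $t_1$,
\begin{equation}\label{F1}
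\sup_{t\le t_1}\|\vec w_N\|_{\H^s}\le t_1^{\frac12+2s+6\eps},\qquad\sup_{t\le t_1}\|w_N\|_2\le C\sqrt{t_1\tau}.
\end{equation}

\subsection{The lower bound}

Let $L=t_1^{2+20\eps}$ and $\P=\pi_{2L}-\pi_L$. We detect the phase shift at frequency $L$ through the symplectic pairing
\[
\Theta(t)=\int\big(\P\dt w_N\cdot\Psi-\P w_N\cdot\dt\Psi\big)\,dx .
\]
By \eqref{Psi},
\begin{equation}\label{Th}
|\Theta(t)|\les L^{1-s}\sqrt{t_1\tau}\,\|\vec w_N(t)\|_{\H^s}.
\end{equation}
Since $\P\Psi=\P u-\P w_N$, It\^o's formula gives, for $t\ge t_0$,
\begin{equation}\label{dTh}
d\Theta=-\bigg(3c_LT\int H_2\,dx+\W(\P u)-\int H_3\,\P w_N\,dx\bigg)dt-\int\P w_N\,dW,
\end{equation}
where $c_L=\sum_{L\le|n|_\infty<2L}\jb n^{-2}\sim1$.

Lemma \ref{LEM:wick} with $\al=1-\eps$ gives $\|\W(\P u)\|_{L^2(\mu_t)}\les T^2L^{\eps-1}$. By \eqref{chaos}, our last functional
\begin{equation}\label{Phi5}
\Phi_5=c\,\big|T^{-2}L^{1-\eps}\,\W(\P u)\big|^{1/2}
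\end{equation}
satisfies \eqref{expm}. Consider regular times in $[t_1^{1-\eps},t_1]$. By $\Phi_5\le\Sigma$ and \eqref{reg},
\[
|\W(\P u)|\les T^2L^{\eps-1}t_1^2\tau^4=o(T^2).
\]
By \eqref{force} and \eqref{high},
\[
\Big|\int H_3\,\P w_N\,dx\Big|\les t_1^{4+6\eps}L^{2\eps-1}\le t_1^{2-9\eps}=o(T^2).
\]
Moreover, \eqref{high} gives $\|\P w_N\|_2\le t_1$ on $[0,t_1]$. The martingale $\int_0^t\ind_{\{\|\P w_N\|_2\le t_1\}}\int\P w_N\,dW$ has variance at most $t_1^3$. By Doob's inequality, it is bounded by $t_1^2$ on $[0,t_1]$, outside an event of probability $O(t_1^{-1})$.

The interval $[t_1^{1-\eps},t_1]$ contains a number of disjoint intervals $[t,2t]$ that is comparable to $\tau$. By \eqref{most}, on one of them the proportion of times that are not calm is $o(1)$. We integrate \eqref{dTh} over this interval and use \eqref{mass}. This gives
\[
|\Theta(2t)-\Theta(t)|\ges t^3\tau\ge t_1^{3-3\eps}\tau .
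\]
In view of \eqref{Th}, for large $t_1$,
\begin{equation}\label{F2}
\sup_{t\le t_1}\|\vec w_N\|_{\H^s}\ge t_1^{\frac12+2s-23\eps}.
\end{equation}

\subsection{Passage to the limit}

Fix $t_0$ and $\eps$. We have proved the following. For large $t_1$ and $N\ge t_1^{10}$, the bounds \eqref{F3}, \eqref{F1}, and \eqref{F2} hold for all $s\in[\frac14,1-\eps]$ on $\Omega_0$, outside an event of probability $O(t_1^{-c})$. The event $\Omega_0$ does not depend on $t_1$, and $\PP(\Omega_0)\ge1-(C_0+1)\sqrt{t_0}$.

For a given path of $\Psi$, these bounds define a closed subset of $C([0,t_1];\H^{1-\eps})$. Let $\mathcal B_j$ be the event that the solution $\vec w$ to \eqref{eqw} violates one of them for $t_1=2^j$. By Lemma \ref{LEM:approx} and Fatou's lemma, for large $j_0$ and every $j_1\ge j_0$,
\[
\PP\bigg(\bigcup_{j=j_0}^{j_1}\mathcal B_j\bigg)\le(C_0+1)\sqrt{t_0}+C\sum_{j\ge j_0}2^{-cj}.
\]
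Let $j_1\to\infty$ and then $j_0\to\infty$. With probability at least $1-(C_0+1)\sqrt{t_0}$, the bounds hold for $\vec w$ and all large dyadic $t_1$. Their left-hand sides are monotone in $t_1$, so they extend to all large $t_1$, up to constant factors. We now let $t_0\to0$ and then $\eps\to0$ along sequences.

The first bound in \eqref{F1} and the bound \eqref{F2} prove Theorem \ref{THM:1}. The second bound in \eqref{F1} proves the first claim of Theorem \ref{THM:2}. Finally, \eqref{F3} shows that almost surely
\[
\lim_{t_1\to\infty}\frac1{\log t_1}\int_2^{t_1}\min(1,\mathcal D(t))\,\frac{dt}t=0 .
\]
A bounded nonnegative function whose averages tend to zero converges to zero along a set of density one. Applying this in the variable $\log t$ yields \eqref{cond}, and completes the proof of Theorem \ref{THM:2}.\qed

\end{document}
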